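\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\e{\varepsilon}\def\ls{\lesssim}
\def\D{\mathsf D}\def\Q{\mathcal Q}\def\B{\mathcal B}\def\L{\mathcal L}\def\K{\mathcal K}
\def\fs{\mathfrak s}\def\fc{\mathfrak c}\def\one{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Gravity-capillary water waves in 3D]{Global solutions of the three-dimensional gravity-capillary water-wave system: the sharp angular threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and scattering for gravity-capillary water waves in three dimensions, for small smooth data with $\beta>1/2$ angular derivatives in $L^2$ and a logarithmic spatial weight. The top Sobolev norm remains bounded. The theorem of Deng, Ionescu, Pausader and Pusateri assumes a weight close to $\jp x$ and a large number of angular derivatives, and it allows this norm to grow. As a corollary, a weight $\jp x^\alpha$ with $\alpha>1/2$ suffices without any angular assumption.

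The threshold $\beta=1/2$ is optimal. Below it we construct arbitrarily small data whose solutions leave a fixed ball of $H^N$, by moving energy along a chain of collinear resonances. In particular, the flat surface is unstable in $H^N$ for large $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Waves on a deep ocean are driven by two restoring forces, gravity and surface tension. When both act, linear waves decay slowly and three of them can resonate. Deng, Ionescu, Pausader and Pusateri \cite{DIPP} showed that small solutions still exist for all times, if the data are localized and very regular under rotations. In this paper we determine how much angular regularity is needed, and we reduce the localization to a logarithm.

\subsection{The water-wave system}
An irrotational perfect fluid fills the region below the graph of $h(\cdot,t):\R^2\to\R$. Let $\phi$ be the trace of its velocity potential and let $G(h)$ be the Dirichlet--Neumann operator. After rescaling the gravity and surface tension constants to $1$, the equations are
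\begin{equation}\label{WW}
\partial_th=G(h)\phi,\qquad
\partial_t\phi=-h+\mathrm{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac{|\nabla\phi|^2}2+\frac{(G(h)\phi+\nabla h\cdot\nabla\phi)^2}{2(1+|\nabla h|^2)}.
\end{equation}
They form a Hamiltonian system \cite{Za} with conserved energy
\[
H=\frac12\int\big(\phi\,G(h)\phi+h^2\big)\,dx+\int\big(\sqrt{1+|\nabla h|^2}-1\big)\,dx .
\]
We identify $(h,\phi)$ with $U:=\jp\nabla h+i|\nabla|^{1/2}\phi$, and we set
\[
\lambda(r):=\sqrt{r+r^3},\qquad\Lambda:=\lambda(|\nabla|),\qquad\Omega:=x_1\partial_2-x_2\partial_1 .
\]
The operator $\jp\Omega^\beta$ multiplies the angular Fourier mode of order $\nu$ by $\jp\nu^\beta$.

\subsection{The main theorem}

\begin{theorem}[Global regularity]\label{main}
Let $\beta\in(1/2,1]$, and let $A$ and $N\in3\mathbb N$ be at least $200/(2\beta-1)$. Assume that
\begin{equation}\label{data}
\|U_0\|_{H^N}+\|\jp\Omega^\beta U_0\|_{L^2}+\|\log^A(2+|x|)\,U_0\|_{L^2}\le\e_0,
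\end{equation}
where $\e_0$ is sufficiently small. Then \eqref{WW} has a unique solution $U\in C([0,\infty):H^N)$ with $U(0)=U_0$. For all $t\ge0$,
\begin{equation}\label{concl}
\|U(t)\|_{H^N}\ls\|U_0\|_{H^N},\qquad\|\jp\Omega^\beta U(t)\|_{L^2}\ls\|\jp\Omega^\beta U_0\|_{L^2},\qquad\|U\|_{L^2_tW_x^{N/2,\infty}}\ls\e_0 .
\end{equation}
The solution scatters: there is $f_\infty\in H^N$ such that
\begin{equation}\label{scat}
\|e^{it\Lambda}U(t)-f_\infty\|_{H^{N-2}}\ls\e_0\|U_0\|_{H^N}\log^{-3}(2+t).
\end{equation}
Two such solutions satisfy $\sup_t\|U(t)-\widetilde U(t)\|_{L^2}\ls\|U_0-\widetilde U_0\|_{L^2}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\alpha\in(1/2,1]$ and $N\in3\mathbb N$, $N\ge400/(2\alpha-1)$. The conclusions above hold, with $\beta=(2\alpha+1)/4$, if $\|U_0\|_{H^N}+\|\jp x^\alpha U_0\|_{L^2}\le\e_0$ and $\e_0$ is sufficiently small.
\end{corollary}

One would like to keep only the first term in \eqref{data}. Our second theorem shows that the resulting statement is false, and that the threshold for $\beta$ cannot be lowered.

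\begin{theorem}[Instability]\label{inst}
Let $\beta\in[0,1/2)$, $\alpha\in[0,1/4)$, and let $N$ be sufficiently large. There is $\bar\e>0$ such that for every $\e>0$ one can find $U_0\in C_c^\infty(\R^2)$ with
\[
\|U_0\|_{H^N}+\|\jp\Omega^\beta U_0\|_{L^2}+\|\jp x^\alpha U_0\|_{L^2}\le\e
\]
whose solution satisfies $\|U(t)\|_{H^N}\ge\bar\e$ at some time $t>0$.
\end{theorem}

The bound \eqref{scat} implies that
\begin{equation}\label{quad}
\sup_t\|e^{it\Lambda}U(t)-U_0\|_{L^2}\le C\|U_0\|_{\mathcal Y}\|U_0\|_{H^N},
\end{equation}
where $\mathcal Y$ is the norm in \eqref{data} or in Corollary \ref{cor}. For this conclusion we can also rule out the endpoint $\beta=1/2$ and the removal of the weight.

\begin{theorem}\label{endp}
Let $N\in3\mathbb N$, $N\ge201$. In each of the following cases there is no $C$ such that \eqref{quad} holds for all Schwartz data that are small in $\mathcal Y$:

(a) the data are radial and $\mathcal Y=H^N$;

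(b) $\|U_0\|_{\mathcal Y}=\|U_0\|_{H^N}+\|\jp\Omega^{1/2}U_0\|_{L^2}+\|\jp x^{1/4}U_0\|_{L^2}$;

(c) $\|U_0\|_{\mathcal Y}=\|U_0\|_{H^N}+\|\jp x^\alpha U_0\|_{L^2}$ with $\alpha<1/2$.
\end{theorem}

\begin{remark}
(i) With the parameters given there, \cite[Theorem 1.1]{DIPP} assumes $4170$ derivatives, $2070$ angular derivatives, and the weight $\jp x^{39/40}$. It bounds the top norm by a small power of $t$. Those data satisfy \eqref{data} with $N=4170$, so their $H^{4170}$ norm is in fact bounded. For $\beta=1$, Theorem \ref{main} needs $201$ derivatives, one angular derivative, and the weight $\log^{200}(2+|x|)$.

(ii) The pointwise rate $t^{-5/6+}$ of \cite{DIPP} uses the stronger weight. We do not improve it, and we obtain no power rate for the data in \eqref{data}.

(iii) We do not know whether all small $H^N$ data give global solutions, possibly with large norms. The endpoint $\alpha=1/2$ in Corollary \ref{cor} also remains open, and we have not optimized $A$ and $N$.
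\end{remark}

\subsection{Background}
For the local theory we refer to \cite{ABZ,La}. In three dimensions, small localized data give global solutions for pure gravity waves \cite{GMS,Wu} and for pure capillary waves \cite{GMS2}. For gravity waves, Zheng \cite{Zh} reduced the weight to any positive power of $\jp x$. Ifrim, Pineau and Tataru \cite{IPT} then removed it entirely, at very low regularity. Those waves have no nontrivial three-wave resonances. Theorem \ref{inst} shows that uniform bounds for nonlocalized data do not survive the addition of surface tension.

To our knowledge, \cite{DIPP} is the best previous global result for \eqref{WW}. On the torus, extended lifespans are proved in \cite{IP,FMM}. Growth of Sobolev norms was recently obtained in \cite{LMMT} for periodic two-dimensional gravity waves with constant vorticity, by a different mechanism.

\subsection{Main ideas}
\subsubsection{Energy estimates}
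We differentiate the equation in time and use the second variation of $H$ as the energy, in the spirit of \cite{RT}. No paralinearization is needed. On resonant triples with high frequency $K$, the cubic part of $H$ has size $K^{-1}$. This cancellation is the depletion factor discovered in \cite{DIPP}. Transversality gains another factor $K^{-1/2}$.

We split each dyadic time interval into $O(K^{3/2})$ pieces, on which the equation at frequency $K$ is perturbative. The gain $K^{-3/2}$ pays exactly for the number of pieces. Frequency-dependent time intervals come from \cite{KT,IKT}, and partitions adapted to the coefficients come from \cite{Ta}. The same argument bounds the difference of two solutions. Comparing $U$ with its rotations then propagates the angular regularity.

\subsubsection{Dispersive analysis}
We propagate no weight. The profile is split into an $L^1$ function, whose interactions gain a power of $t$, and a remainder that is logarithmically small. Logarithmic bounds do not distinguish $t$ from $t^\kappa$, so any small power gain suffices. This gain is a version of the main $L^2$ lemma of \cite{DIPP}. We need it at all frequencies, and we derive it from a qualitative nondegeneracy property.

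\subsubsection{Instability}
As in \cite{CKSTT}, energy travels along a finite chain of resonances. We place the chain in long wave packets by geometric optics (compare \cite{CF}). Its couplings are tuned to those of the perfect state transfer chain of \cite{CDEL}.

\subsection{Organization}
Section \ref{s2} states the main propositions and deduces Theorem \ref{main}. Section \ref{s3} and the appendix describe the Hamiltonian. Sections \ref{s4}--\ref{s5} contain the energy estimates, Section \ref{s6} the dispersive analysis, and Section \ref{s7} the geometry of the resonances. Theorems \ref{inst} and \ref{endp} are proved in Section \ref{s8}.

\section{The main propositions}\label{s2}

We use the following form of the local theory; see \cite[Proposition 2.1(i)]{DIPP} and \cite{ABZ}.

\begin{proposition}[Local existence]\label{loc}
For $N\ge10$ there is $\bar\e>0$ such that data with $\|U_0\|_{H^N}\le\bar\e$ have a unique solution $U\in C([0,1]:H^N)$.
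\end{proposition}

\subsection{Definitions and notation}
Let $p=200$, $\D=-i\Lambda$, and $\jp{F,G}=\Re\int F\overline G$. We write
\[
\|F\|_{W^{s,q}}=\|\jp\nabla^sF\|_{q},\qquad\|F\|_{H^{s,b}}=\|\jp\nabla^s\jp\Omega^bF\|_2,\qquad\B=W^{2,p}.
\]
Fix an even bump function $\varphi\ge0$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_K$, $K\in2^{\mathbb Z}$, be the associated Littlewood--Paley operators, and let $R_\theta$ be the rotation by $\theta$. Put $\beta_*=2\beta-1$ and fix $1/2<\beta_0<\beta_1<\beta$ with $1-\beta_0/\beta_1\ge2\beta_*/5$.

For a function $w$ on $\R$ with values in a Hilbert space $\mathcal H$, let
\[
\|w\|_{X(\mathcal H)}:=\sup_t\|w(t)\|+\sup_{s>0}s^{-1/2}\|w(\cdot+s)-w\|_{L^2_t\mathcal H}.
\]
Applied to profiles, this is a Besov variant of Bourgain's $X^{0,1/2}$ norm. We write $X=X(L^2)$. Let $w_\mu=\mu\psi(\mu\,\cdot)*w$, where $\widehat\psi=\varphi$.

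\begin{lemma}\label{X}
Let $J=[t_0,t_1]$.

(i) $\|\one_Jw\|_X\ls\|w\|_X$ and $\|\one_Jw\|_X\ls\sup_J\|w\|+\|w_t\|_{L^1(J)}$.

(ii) $\mu^{1/2}\|w-w_\mu\|_{L^2}+\mu^{-1/2}\|\partial_tw_\mu\|_{L^2}\ls\|w\|_X$. If $w$ is supported in an interval of length $T$, then $\int\|\widehat{w_\mu}(\tau)\|\,d\tau\ls\log(2+\mu T)\|w\|_X$.

(iii) $\|\one_J(w-w(t_0))\|_X\ls\sup_{\|z\|_X\le1}\big|\int_J\jp{w_t,z}\,dt\big|$.
\end{lemma}

\begin{proof}
Part (i) follows from the definition. In (ii), both $w-w_\mu$ and $\partial_tw_\mu$ are averages of differences of $w$. By Plancherel, the region $|\tau|\le1/T$ and each dyadic block in $\tau$ contribute $O(\|w\|_X)$ to the last integral.

For (iii), bound the supremum by testing with $z=\one_{[t_0,t]}g$. This also controls the jump at $t_1$. To bound $\int_t^{t+s}\one_Jw_t$ in $L^2_t$, pair it with $y\in L^2_t\mathcal H$. The resulting test function $z(t)=\int_{t-s}^ty$ satisfies $\|z\|_X\ls s^{1/2}\|y\|_{L^2}$.
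\end{proof}

The absolute constant $c_0\in(0,1/8]$ below is fixed in Lemma \ref{free}.

\begin{definition}\label{adm}
Let $m\ge1$, $T=2^m$, and let $I\subset[T-2,2T-2]$ be an interval. A function $V$ is \emph{admissible} on $I$, with size $\fs$ and control function $\fc(t)$, if $V=e^{-it\Lambda}(f^\flat+v(t))$ and
\begin{gather*}
T^{-c_0}\|f^\flat\|_{W^{12,1}}+\|\one_Iv\|_{X(H^{12,\beta_0})}+\|\fc\|_{L^2(I)}\le\fs,\\
\|V(t)\|_{W^{12,p}}\le\fc(t),\qquad\|(\partial_t+i\Lambda)V(t)\|_{W^{12,p}}\le\fc(t)^2 .
\end{gather*}
An interval $J\subset I$ is \emph{$K$-short} if $|J|\le\jp K^{-3/2}T$ and $\int_J\fc^2\le\jp K^{-3/2}\fs^2$.
\end{definition}

The interval $I$ splits into $O(\jp K^{3/2})$ intervals that are $K$-short. For $K\ge K'$, a $K'$-short interval splits into $O(\jp K^{3/2}\jp{K'}^{-3/2})$ of them.

\subsection{The bootstrap}
Let $U$ be a solution on $[0,T_*]$ with profile $f=e^{it\Lambda}U$. Put $t_m=2^m-2$ and $I_m=[t_m,t_{m+1}]\cap[0,T_*]$. We assume that, for all $m\ge1$ and some small $\e_1\ge\e_0$,
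\begin{gather}
\sup_t\|U(t)\|_{H^N}+\|\one_{I_m}f\|_{X(H^{N-2})}+\|\one_{I_m}f\|_{X(H^{-2,\beta_1})}\le\e_1,\label{B1}\\
\|\one_{I_m}(f-f(t_m))\|_{X(H^{-2})}\le\e_1m^{-A}.\label{B2}
\end{gather}

\begin{proposition}[Improved dispersive control]\label{disp}
Assume \eqref{data}, \eqref{B1} and \eqref{B2}. Then $U$ is admissible on each $I_m$, with size $C\e_1m^{-10}$ and control function $C\|U(t)\|_{W^{N/2+5,p}}$. Moreover, \eqref{B2} holds with $C\e_1^2$ in place of $\e_1$.
\end{proposition}

\begin{proposition}[Improved energy control]\label{ener}
Let $U$ and $\widetilde U$ be solutions with $H^N$ norms at most $\e_1$, both admissible as in Proposition \ref{disp}. Then
\begin{gather}
\sup_t\|U(t)\|_{H^N}\ls\|U_0\|_{H^N},\qquad\|\one_{I_m}(f-f(t_m))\|_{X(H^{N-2})}\ls\e_1m^{-4}\|U_0\|_{H^N},\label{E1}\\
\sup_t\|U(t)-\widetilde U(t)\|_2+\|\one_{I_m}(f-\widetilde f)\|_{X(H^{-2})}\ls\|U_0-\widetilde U_0\|_2 .\label{E2}
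\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Apply \eqref{E2} with $\widetilde U=R_\theta U$, and note that $\|R_\theta U_0-U_0\|_2\ls|\theta|^\beta\e_0$. For $0<b<1$ we have
\begin{equation}\label{frac}
\|\jp\Omega^bg\|_2^2\approx\|g\|_2^2+\int_0^1\|R_\theta g-g\|_2^2\,\theta^{-1-2b}\,d\theta .
\end{equation}
Taking $b=\beta_1$ and using \eqref{E1}, we find that the left side of \eqref{B1} is at most $C\e_0$. So both assumptions improve if $\e_1$ is a large multiple of $\e_0$.

On any compact interval on which $\|U\|_{H^N}$ is small, \eqref{diffflux} below and Gronwall's inequality give $\|R_\theta U-U\|_2=O(|\theta|^\beta)$. By the equation, $f$ is then locally Lipschitz with values in $H^{N-2}\cap H^{-2,\beta_1}$. By Lemma \ref{X}(i), the assumptions hold for short times, and the improved bounds imply them on a slightly longer interval. With Proposition \ref{loc}, this shows that they hold for all times.

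The angular bound in \eqref{concl} follows from \eqref{E2} and \eqref{frac}, or from difference quotients if $\beta=1$. The $L^2_t$ bound is part of admissibility. Summing \eqref{E1} in $m$ gives \eqref{scat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Cut $U_0$ smoothly and radially into pieces with $\jp\xi\approx K$ and $\jp x\approx R$. Each piece has $L^2$ norm $\ls\e_0\min(R^{-\alpha},K^{-N})$, and $\jp\Omega^\beta$ costs a factor $(RK)^\beta$. The sum converges since $\beta/\alpha+\beta/N<1$. Thus \eqref{data} holds with $C\e_0$.
\end{proof}

\section{The structure of the Hamiltonian}\label{s3}

In terms of $U$, the system \eqref{WW} reads $U_t=\D\nabla H(U)$. The next lemma is proved in the appendix.

\begin{lemma}\label{Ham}
If $U\in L^2$ and $\|U\|_\B$ is small, then $H(U)=\frac12\|U\|_2^2+\sum_{d\ge3}H_d(U,\dots,U)$. The forms $H_d$ are symmetric, real multilinear and translation invariant, and
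\begin{equation}\label{multi}
|H_d(U_1,\dots,U_d)|\le C^d\|U_1\|_2\|U_2\|_2\prod_{j\ge3}\|U_j\|_\B .
\end{equation}
The cubic term is $\frac12\int h\,(|\nabla\phi|^2-(|\nabla|\phi)^2)\,dx$.
\end{lemma}

Define $G_d$ by $\jp{G_d(U_1,\dots,U_d),Z}=(d+1)H_{d+1}(U_1,\dots,U_d,Z)$. Put $Q=2G_2$, $\Q=6H_3$, and $R(U)=\sum_{d\ge3}G_d(U,\dots,U)$. Then
\[
U_t=\D\big(U+\tfrac12Q(U,U)+R(U)\big),\qquad\jp{Q(V,W),Z}=\Q(V,W,Z).
\]
From \eqref{multi}, the Leibniz rule and interpolation,
\begin{gather}
\|R(U)-R(\widetilde U)\|_2\ls(\|U\|_\B+\|\widetilde U\|_\B)^2\|U-\widetilde U\|_2,\qquad\|\nabla H(U)-U\|_{W^{-2,p'}}\ls\|U\|_2^2,\label{Rdiff}\\
\|G_d(V_1,\dots,V_d)\|_{H^{3/2}}\le C^d\|V_1\|_{H^{3/2}}\prod_{j\ge2}\|V_j\|_{W^{4,p}}.\label{G32}
\end{gather}
We also have a tame bound. Suppose that $\sigma_j\ge0$, $\sigma:=\sum\sigma_j<N$, $\|V_j\|_{H^{N-\sigma_j}}\le B$, and $\|P_{\le K}V_j\|_\B\le K^{\sigma_j}\fc$ for $K\ge1$. Then
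\begin{equation}\label{tame}
\|G_d(V_1,\dots,V_d)\|_{H^{N-\sigma}}\le C^d\fc^{d-1}B .
\end{equation}
Indeed, decompose according to the largest input frequency $K\ge1$. Each piece has frequency $\ls dK$. We bound it in $L^2$ by \eqref{multi}, placing that input in $L^2$.

\subsection{The cubic term}
Let $U^+=U$, $U^-=\overline U$, and $r_j=|\xi_j|$. For a real constant $c_*\ne0$,
\[
\Q(U_1,U_2,U_3)=\sum_{\iota\in\{\pm\}^3}\int_{\xi_1+\xi_2+\xi_3=0}q_\iota\prod_j\widehat{U_j^{\iota_j}}(\xi_j),\qquad
q_\iota=c_*\sum_{\rm cyclic}\iota_2\iota_3\frac{r_1^2-(r_2-r_3)^2}{\jp{r_1}\sqrt{r_2r_3}} .
\]
The associated phase is $\Phi=\sum_j\iota_j\lambda(r_j)$. On a dyadic region $r_j\approx K_j$ we write $M=\min K_j$ and $K=\max K_j$. A \emph{symbol of size $\mathsf M$} is the restriction to $\sum\xi_j=0$ of a function whose derivatives $\partial^\gamma$ are $O(\mathsf M\prod K_j^{-|\gamma_j|})$. The corresponding form obeys H\"older's inequality with constant $O(\mathsf M)$.

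\begin{lemma}\label{sym}
The function $q_\iota$ is a symbol of size $M^{1/2}\jp K^{-1/2}$. If $K\gg\jp M$ and the two high frequencies carry opposite signs, then $q_\iota=q'+\Phi q''$, where $q'$ and $q''$ are symbols of sizes $\jp MK^{-1}$ and $M^{-1/2}K^{-1}$.
\end{lemma}

\begin{proof}
By symmetry let $r_1\approx M$. Put $d=r_2-r_3$ and $e(r)=\sqrt r/\jp r$. Then
\begin{equation}\label{qform}
\frac{q_\iota}{c_*}=\iota_2\iota_3\frac{r_1^2-d^2}{\jp{r_1}\sqrt{r_2r_3}}+\iota_1\frac{r_2+r_3-r_1}{\sqrt{r_1r_2r_3}}\Big[\iota_3(r_1+d)e(r_2)+\iota_2(r_1-d)e(r_3)\Big].
\end{equation}
Here $d=\xi_1\cdot(\xi_3-\xi_2)/(r_2+r_3)$ is a symbol of size $M$. The two terms thus have sizes $M^2/(\jp MK)$ and $(MK)^{1/2}/\jp K$, which gives the first claim.

If $\iota_2=-\iota_3$, the bracket equals $\iota_3d\,(e(r_2)+e(r_3)+r_1e[r_2,r_3])$, where $e[\cdot,\cdot]$ is the divided difference. Now substitute $d=\iota_2(\Phi-\iota_1\lambda(r_1))/\lambda[r_2,r_3]$, and note that $\lambda[r_2,r_3]\approx K^{1/2}$.
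\end{proof}

Summing the first bound over dyadic regions gives, for $s\ge0$,
\begin{equation}\label{Qp}
\|Q(F,G)\|_{W^{s,p}}\ls\|F\|_{W^{s+1,p}}\|G\|_{W^{s+1,p}} .
\end{equation}

\subsection{High order derivatives}
Let $n=2N/3$, $U_j=\partial_t^jU$, and $E_j=U_j-\D^jU$.

\begin{lemma}\label{time}
Let $U$ be a solution with $B=\|U(t)\|_{H^N}$ small, and let $\fc=\|U(t)\|_{W^{N/2+5,p}}$. Then
\[
\|E_j\|_{H^{N-3j/2}}\ls\fc B\quad(j\le n),\qquad\|E_j\|_{W^{s,p}}\ls\fc^2\quad(s\ge0,\ s+3j/2\le N/2+4).
\]
\end{lemma}

\begin{proof}
We have $E_j=\sum_{i<j}\D^{j-i}\partial_t^i(\frac12Q(U,U)+R(U))$. Assume the first bound for all $i<j$. By Sobolev embedding, $\|P_{\le K}U_i\|_\B\ls K^{3i/2}\fc$. So \eqref{tame} applies with $\sigma=3i/2$, and it gives the first bound for $j$.

It also shows that $R$ contributes $O(\fc^2B)$ in $H^{N-3j/2}\subset W^{s,p}$. Finally, the first bound implies $\|U_i\|_{W^{N/2+5-3i/2,p}}\ls\fc$, so \eqref{Qp} controls the contribution of $Q$ to the second bound.
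\end{proof}

\section{Energy estimates, I: proof of Proposition \ref{ener}}\label{s4}

The main tool is the following estimate, which is proved in Section \ref{s5}.

\begin{proposition}\label{tri}
Let $V$ be admissible on $I$ with size $\fs\ls1$. Let $M$ and $K$ be the smallest and the largest of the dyadic numbers $L,K_2,K_3$, and let $J\subset I$ be $K$-short. Then
\[
\Big|\int_J\Q(P_LV,e^{-it\Lambda}P_{K_2}w,e^{-it\Lambda}P_{K_3}z)\,dt\Big|\ls\frac{m^4\,\Gamma\,\fs}{\jp L^{8}\jp K^{3/2}}\|\one_JP_{K_2}w\|_X\|\one_JP_{K_3}z\|_X,
\]
where $\Gamma:=\min\{1,(T\min(M,1)/\jp K)^{1/2}\}$.
\end{proposition}

The integral vanishes unless the two largest frequencies are comparable, and the sum of $\Gamma$ over such triples is $O(m^2)$. Any input may be multiplied by a power of $\D$, at the cost of that power of $\lambda$ at its frequency. Indeed, the normalized multipliers preserve $X$ and admissibility.

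\begin{lemma}\label{short}
Let $V$ be admissible on $I$, with $m^6\fs\ll1$ and $\fc$ bounded. Let $W=e^{-it\Lambda}w$ satisfy
\[
W_t=\D(W+Q(V,W)+\mathcal R),\qquad\|W\|_{H^s}\le B,\qquad\|\mathcal R\|_{H^s}\ls\fc^2B,
\]
where either $s=0$, or $s=N$ and $V=W/2$. Then
\[
\|\one_JP_Kw\|_X\ls\jp K^{-s}B\ \text{ for $K$-short }J,\qquad\|\one_I(w-w(\inf I))\|_{X(H^{s-2})}\ls m^6\fs B .
\]
\end{lemma}

\begin{proof}
Let $B_*$ be the supremum of $\jp K^s\|\one_JP_Kw\|_X$ over all $K$ and all $K$-short $J$. It is finite by Lemma \ref{X}(i), since $|J|\le T\jp K^{-3/2}$.

Fix $K_3$, a $K_3$-short $J$, and $z$ with $\|z\|_X\le1$. Decompose $Q(V,W)$ into the terms $Q(P_LV,P_{K_2}W)$. If $s=N$, symmetry lets us assume $L\le K_2$, so that $K_2\gtrsim K_3$. For each term, split $J$ into $K$-short intervals and apply Proposition \ref{tri}. Bound $\mathcal R$ in $L^1_tL^2_x$. This gives
\[
\jp{K_3}^s\Big|\int_J\jp{P_{K_3}w_t,z}\,dt\Big|\ls\lambda(K_3)\jp{K_3}^{-3/2}\big(m^6\fs B_*+\fs^2B\big).
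\]
By Lemma \ref{X}(iii), $B_*\ls B+m^6\fs B_*$, so $B_*\ls B$. For the second claim, sum the last display over $O(\jp{K_3}^{3/2})$ intervals and use $\sum\lambda(K_3)\jp{K_3}^{-2}<\infty$.
\end{proof}

\begin{lemma}\label{iden}
Let $\L(t)$ be a $C^1$ family of bounded symmetric operators on $L^2$. If $W\in C_tL^2$, $F\in C_tH^{3/2}$, and $W_t=\D(\L W+F)$, then
\[
\frac{d}{dt}\jp{\L W,W}=\jp{\L_tW,W}+2\jp{\D F,\L W}.
\]
\end{lemma}

\begin{proof}
Mollify in time at scale $\delta$, and put $Y^\delta=(\L W+F)^\delta$. Then $\D Y^\delta=W^\delta_t\in L^2$, so $\jp{Y^\delta,W_t^\delta}=0$. Hence
\[
\jp{\L W^\delta,W_t^\delta}=\jp{\L W^\delta-(\L W)^\delta,W_t^\delta}+\jp{\D F^\delta,Y^\delta}.
\]
The first term is $O(\delta)\cdot o(1/\delta)$. The second tends to $\jp{\D F,\L W}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ener}]
On $I_m$ we have $m^6\fs\ls\e_1m^{-4}$.

{\bf Step 1: differences.} Let $W=U-\widetilde U$ and $V=(U+\widetilde U)/2$, which is admissible. Then $W_t=\D\L W$, where $\L$ is the average of the Hessian of $H$ over the segment $[\widetilde U,U]$. By \eqref{multi} and Lemma \ref{time}, $\L=1+Q(V,\cdot)+\L_2$ with $\|\L_2\|+\|\partial_t\L_2\|\ls\fc^2$. Thus $\mathcal E:=\jp{\L W,W}\approx\|W\|_2^2$, and
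\begin{equation}\label{diffflux}
\frac{d}{dt}\mathcal E=\Q(\D V,W,W)+O(\fc^2\mathcal E).
\end{equation}
Decompose in frequency and split $I_m$ into $K$-short intervals. Proposition \ref{tri} and Lemma \ref{short}, with $s=0$, give
\begin{equation}\label{incr}
\sup_{t\in I_m}|\mathcal E(t)-\mathcal E(t_m)|\ls m^6\fs\sup_{I_m}\mathcal E\ls\e_1m^{-4}\sup_{I_m}\mathcal E .
\end{equation}
Hence $\mathcal E(t)\ls\mathcal E(0)$. Together with Lemma \ref{short}, this proves \eqref{E2}.

{\bf Step 2: the top norm.} Now let $\L$ be the Hessian of $H$ at $U$, and let $B=\sup_{I_m}\|U\|_{H^N}$. Then $\partial_tU_n=\D(\L U_n+F)$, where $F$ is a sum of terms $G_d(U_{j_1},\dots,U_{j_d})$ with $\sum j_i=n$ and all $j_i\le n-1$. At most one index exceeds $n/2$. We place the factor with the largest index in $H^{3/2}$, and use \eqref{G32} and Lemma \ref{time}. This gives $\|F\|_{H^{3/2}}\ls\fc B$ and
\[
F=\frac12\sum_{0<j<n}\binom njQ(\D^jU,\D^{n-j}U)+O_{H^{3/2}}(\fc^2B).
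\]
By Lemma \ref{time}, $\mathcal E:=H(U)+\jp{\L U_n,U_n}\approx\|U\|_{H^N}^2$. By Lemma \ref{iden},
\[
\frac d{dt}\mathcal E=\Q(\D U,\D^nU,\D^nU)-\sum_{0<j<n}\binom nj\Q(\D^jU,\D^{n-j}U,\D^{n+1}U)+O(\fc^2B^2).
\]
In each cubic term the three exponents are positive and add up to $2n+1$. On a dyadic region they therefore cost at most $\lambda(M)\jp K^{2N}$.

We apply Proposition \ref{tri} with the input of lowest frequency in the first slot. The other two inputs are bounded by Lemma \ref{short} with $s=N$, which applies by \eqref{tame}. We obtain \eqref{incr} again, and \eqref{E1} follows.
\end{proof}

\section{Energy estimates, II: proof of Proposition \ref{tri}}\label{s5}

Fix $\iota$, and let $q$ be $q_\iota$ multiplied by slightly enlarged dyadic cutoffs. We rename $\one_JP_{K_2}w$ and $\one_JP_{K_3}z$ as $w$ and $z$, and normalize them in $X$. Note that $\|P_LV\|_\infty\ls\jp L^{-11}\fc$. By Lemma \ref{sym}, the integral is bounded by
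\[
M^{1/2}\jp K^{-1/2}\jp L^{-11}|J|^{1/2}\|\fc\|_{L^2(J)}\le(TM/\jp K)^{1/2}\jp L^{-11}\jp K^{-3/2}\fs .
\]
This suffices if $\Gamma<1$ or $m=1$. So we assume $m\ge2$ and $T^{-1}\le M\le K\le T$.

We call a triple \emph{near-resonant} if $|\Phi|\le\lambda(\min r_j)/16$. Let $\mu_0=c\lambda(M)$, with $c$ so small that $|\Phi|\le2\mu_0$ implies near-resonance. We write
\[
q=q^0+\sum_{\mu=2^l\mu_0,\ l\ge1}q^\mu,\qquad q^0=q\varphi(\Phi/\mu_0),\qquad q^\mu=q\,[\varphi(\Phi/\mu)-\varphi(2\Phi/\mu)].
\]

\subsection{Large modulations}
We claim that the forms with multipliers $q^\mu$ and $\mu q^\mu/\Phi$ are bounded on $L^\infty\times L^2\times L^2$ by $C\jp L^2\mathsf q_\mu$, where
\[
\mathsf q_\mu:=\min\big(M^{1/2}\jp K^{-1/2},\ \mu M^{-1/2}\jp K^{-1}\big).
\]
The second entry is smaller, by more than a constant, only if $\mu\ll M\jp K^{1/2}$. Then $K\gg\jp M$, and the high frequencies must carry opposite signs. So, by Lemma \ref{sym}, it suffices to show that a smooth cutoff in $\Phi/\mu$ costs at most $\jp L^2$.

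Write the cutoff as a rapidly convergent superposition of the functions $e^{is\Phi/\mu}$. The parts of $\Phi$ that depend only on $\xi_2$ or only on $\xi_3$ give unitary operators on $L^2$. If $\lambda(L)\ls\mu$, what remains is $\iota_1\lambda(r_1)$, a symbol of size $\mu$. Otherwise $L\approx K\gg M$, say $M=K_2$, and $\iota_1=-\iota_3$. We then keep $\iota_1(\lambda(r_1)-\lambda(r_3))$, a symbol of size $M\lambda(K)/K\ls\mu\jp L^{1/2}$. In both cases, after rescaling, the embedding $H^4(\R^6)\subset\mathcal FL^1$ bounds the cost by $\jp s^4\jp L^2$. The claim follows.

Let $\mathsf b(t)[w,z]$ be the form with multiplier $iq^\mu/\Phi$, evaluated at $(P_LV,e^{-it\Lambda}w,e^{-it\Lambda}z)$. Then $\partial_t\mathsf b=\mathsf b_1+\mathsf b_2$. Here $\mathsf b_1$ is the form with multiplier $q^\mu$ that we must estimate, and $\mathsf b_2$ is $\mathsf b$ with $(\partial_t+i\Lambda)V$ in place of $V$. We have
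\begin{equation}\label{nf}
\Big|\int_J\mathsf b_1[w,z]\,dt\Big|\ls\mu^{1/2}\|\mathsf b\|_{L^2(J)}+\mu^{-1/2}\|\mathsf b_1\|_{L^2(J)}+\|\mathsf b_2\|_{L^1(J)} .
\end{equation}
This is immediate if $|J|\le1/\mu$. Otherwise, averaging over intervals of length $1/\mu$ shows that the right side controls $\sup_J\|\mathsf b\|$. We then replace $w,z$ by $w_\mu,z_\mu$ and integrate by parts, using Lemma \ref{X}(ii) in both steps.

Since $J$ is $K$-short, the right side of \eqref{nf} is
\[
\ls\jp L^{-9}\big(\mathsf q_\mu\mu^{-1/2}\jp K^{-3/4}\fs+\mathsf q_\mu\mu^{-1}\jp K^{-3/2}\fs^2\big).
\]
Finally, $\sum_\mu\mathsf q_\mu\mu^{-1/2}\ls\jp K^{-3/4}$ and $\sum_\mu\mathsf q_\mu\mu^{-1}\ls1$. So these terms are acceptable.

\subsection{Small modulations}
If $q^0\ne0$, then $K\gtrsim1$ by Lemma \ref{geo}, and $|q^0|\ls\jp M/K$ by Lemma \ref{sym}. Let $\Q^0$ be the form with multiplier $q^0$. Fix $\zeta\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$. For $\tau\in\R$, set
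\[
\mathcal T:=\int\zeta(t/T)e^{it\tau}\Q^0(e^{-it\Lambda}f_1,e^{-it\Lambda}f_2,e^{-it\Lambda}f_3)\,dt .
\]

\begin{lemma}\label{free}
There is $c_0\in(0,1/8]$ such that, if $\|f_2\|_2=\|f_3\|_2=1$, then uniformly in $\tau$
\begin{align}
|\mathcal T|&\ls m\jp L^2K^{-3/2}\big\|\sup_\theta|\widehat{f_1}(re^{i\theta})|\big\|_{L^2(rdr,\,r\approx L)},\label{F1}\\
|\mathcal T|&\ls T^{-c_0}\jp L^4K^{-3/2}\|f_1\|_{L^1}.\label{F2}
\end{align}
\end{lemma}

The lemma completes the proof of Proposition \ref{tri}. Indeed, insert $\zeta(t/T)$ and mollify $\one_Iv$, $w$, $z$ with $\mu=T^{10}$. By Lemma \ref{X}(ii) and Young's inequality, the error is $O(T^{-4}\jp L^{-8}\fs)$, which is acceptable since $K\le T$. Now expand the mollified functions in their time Fourier transforms. Each expansion costs a factor $m$. Apply \eqref{F2} to $f^\flat$, and apply \eqref{F1} to $v$, using $\beta_0>1/2$.

\begin{proof}[Proof of Lemma \ref{free}]
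{\bf Step 1: radial coordinates.} The multiplier of $\mathcal T$ is $q^0\,T\widehat\zeta(T(\Phi-\tau))$, which depends only on $r_1,r_2,r_3$. These are the sides of a triangle. Let $\mathcal A$ be its area and $\theta$ the angle opposite to $r_1$. Let $a\le b\le c$ be the ordered sides, and put $D=a+b-c$. We use the coordinates
\begin{equation}\label{coord}
x=\iota_2\lambda(r_2),\qquad y=\iota_3\lambda(r_3),\qquad\sigma=\Phi,\qquad\omega_1:=\iota_1\lambda(r_1)=\sigma-x-y .
\end{equation}
Let $F_1(r)$ be the supremum of $|\widehat{f_1}|$ on the circle of radius $r$, and let $F_2,F_3$ be the angular $L^2$ norms of $\widehat{f_2},\widehat{f_3}$. Put $g_j=F_j\,(r_j/\lambda'(r_j))^{1/2}$, so that $\|g_j\|_2=\|F_j\|_{L^2(rdr)}$ in the new coordinates. Apply the Cauchy--Schwarz inequality in the common rotation of $\xi_2$ and $\xi_3$, and use $d\theta=r_1dr_1/(2\mathcal A)$. We get
\begin{equation}\label{rad}
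|\mathcal T|\ls\iiint T|\widehat\zeta(T(\sigma-\tau))|\,|q^0|\,\K\,g_1(\omega_1)g_2(x)g_3(y)\,dxdyd\sigma,\qquad\K:=\frac1{\mathcal A}\prod_j\Big(\frac{r_j}{\lambda'(r_j)}\Big)^{1/2}.
\end{equation}

By \eqref{Ksize}, $\K\ls T^CD^{-1/2}$. For fixed $D$, the integral in the two remaining radii is of convolution type. So the region $D\le T^{-C'}$ contributes $O(T^{-10}\|g_1\|_2)$ if $C'$ is large, and we discard it.

By symmetry, consider the part where $r_2\le r_3$. For fixed $\sigma$ and any near-resonant set $E$, the Cauchy--Schwarz inequality and Lemma \ref{ker} give
\begin{equation}\label{CS}
\begin{split}
\iint_E\K g_1g_2g_3\,dxdy&\ls\Big(\sup_x\int\one_E\K^2\,dy\Big)^{1/2}\Big(\sup_y\int\one_Eg_1^2\,dx\Big)^{1/2}\\
&\ls m\jp LK^{-1/2}\Big(\sup_y\int\one_Eg_1^2\,dx\Big)^{1/2}.
\end{split}
\end{equation}
Since $|q^0|\ls\jp L/K$, this proves \eqref{F1}.

{\bf Step 2: the degenerate set.} By translation invariance, it suffices to prove \eqref{F2} for $\widehat{f_1}=1$. Then $g_1^2\ls\jp L$. Let $R=T^\kappa$, with $\kappa$ small. The right side of \eqref{F1} is $O(m\jp L^2LK^{-3/2})$, which suffices unless $1/R\ll L\ll R$.

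In that range we use the set $E_R$ and the constant $C_1$ of Lemma \ref{nondeg}. Choose a cutoff $\chi=\psi_1(R^{C_1}K\sin\theta)\,\psi_1(R^{C_1}K\theta_{xy})$, where $\psi_1$ is smooth, vanishes near $0$, and is such that $\chi=1$ outside $E_R$. By \eqref{CS} and Lemma \ref{nondeg}, the factor $1-\chi$ contributes $O(m\jp L^3K^{-3/2}R^{-1/2})$.

{\bf Step 3: oscillation.} The remaining bilinear form in $f_2,f_3$ is diagonal in the angular modes. Up to a constant factor, its kernel on the mode $\nu$ is
\[
K^{-3/2}\int T\widehat\zeta(T(\sigma-\tau))\,\mathsf A(x,y,\sigma)\cos\Big(\frac\nu KS(x,y,\sigma)\Big)\,d\sigma,\qquad\mathsf A=K^{3/2}q^0\K g_1\chi,\quad S=K\theta .
\]
The amplitude $\mathsf A$ is smooth and supported in $|x+y|\ls R^{3/2}$. By Lemma \ref{nondeg}, on its support $|S_{xy}|\ge R^{-C}$, and the derivatives of $\mathsf A$ and $S$ are $O(R^C)$.

Suppose $|\nu|\le KT^{1/2}$. Then $\mathsf A\cos(\nu S/K)$ is Lipschitz in $\sigma$ with constant $O(R^CT^{1/2})$. Since $\int\widehat\zeta=0$, the integral is $O(R^CT^{-1/2})$, and Schur's test applies.

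Suppose $|\nu|\ge KT^{1/2}$. Fix $\sigma$ and partition the $(x,y)$ plane smoothly into squares of side $R^{-C}$, on which $S_{xy}$ is essentially constant. Only $O(R^{C'})$ squares occur in each row or column. On each square, two integrations by parts bound the $TT^*$ kernel by $R^C(1+|\nu/K||x-x'|)^{-2}$. The operator norm is therefore $O(R^C|\nu/K|^{-1/2})$.

In both cases the contribution is $O(K^{-3/2}R^CT^{-1/4})$. Taking $\kappa$ small gives \eqref{F2}.
\end{proof}

\section{Dispersive analysis: proof of Proposition \ref{disp}}\label{s6}

\subsection{Linear estimates}
The first bound below belongs to the family of Strichartz estimates with angular regularity \cite{Tao,CL}. We include a proof because $\lambda''$ vanishes at one point.

\begin{lemma}\label{lin}
For $s\ge0$,
\[
\|e^{-it\Lambda}g\|_{L^2_tW^{s,p}}\ls\|g\|_{H^{s+1,1/5}},\qquad\|e^{-it\Lambda}g\|_{W^{s,p}}\ls\jp t^{-3/4}\|g\|_{W^{s+2,1}} .
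\]
\end{lemma}

\begin{proof}
Rescale the frequency $L$ to $1$. The functions $\widetilde\lambda(r)=\lambda(Lr)/\lambda(L)$ satisfy $\widetilde\lambda'\approx1$ and $|\widetilde\lambda''|+|\widetilde\lambda'''|\approx1$ for $r\approx1$, uniformly in $L$. By van der Corput's lemma, the kernel $k$ of the localized flow is $O(\jp t^{-5/6})$. It is $O(\jp t^{-2})$ when $|x|\ll|t|$. Interpolating with $L^2$ and summing over $L$ gives the second bound.

By $TT^*$, the norm of the flow from $L^2$ to $L^2_tL^\infty(|x|\le2R)$ is $O(R^{1/12})$ for $R\ge1$. So the angular modes $|\nu|\ge R^{1/2}$ contribute $R^{1/12-1/10}\|\jp\Omega^{1/5}g\|_2$.

For a single mode $|\nu|\le R^{1/2}$ and radii $s_1,s_2\approx R$, the $TT^*$ kernel is
\[
\int e^{-it\widetilde\lambda(r)}J_\nu(rs_1)J_\nu(rs_2)\chi(r)\,dr,
\]
with $\chi$ a bump function. For $z\gtrsim1+\nu^2$ we have $J_\nu(z)=z^{-1/2}\Re(c_\nu(z)e^{iz})$, where $|c_\nu|+z|c_\nu'|\ls1$. To see this, put $u=z^{1/2}J_\nu$ and $c_\nu=(u-iu')e^{-iz}$; Bessel's equation gives $|c_\nu'|\le(1+\nu^2)z^{-2}|c_\nu|$.

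Hence the kernel is $O(R^{-1}\jp t^{-1/3})$. It is also $O(t^{-2})$ for $|t|\gg R$, being an angular Fourier coefficient of $k$. So each of these modes has norm $O(R^{-1/6})$ on $|x|\approx R$. By Cauchy--Schwarz, together they contribute $R^{3/20-1/6}\|\jp\Omega^{1/5}g\|_2$.

Both exponents equal $-1/60$. Passing to $L^p$ costs $R^{1/100}$, so we can sum over dyadic $R$. Undoing the scaling gives the factor $L^{1-2/p}\lambda(L)^{-1/2}$, and we sum over $L$.
\end{proof}

Write $v=v_1+(v-v_1)$, and use Lemma \ref{X}(ii) and Sobolev embedding. For $v$ supported in $I_m$ we obtain
\begin{equation}\label{transfer}
\|e^{-it\Lambda}v(t)\|_{L^2_tW^{s,p}}\ls m\|v\|_{X(H^{s+1,1/5})} .
\end{equation}

\subsection{The main decomposition}
Fix $m$, and let $T=2^m$ and $\delta=m^{1-A}$. All $X$ norms below refer to functions restricted to $I_m$.

{\bf Step 1.} We claim that $f=f^1+v^1$ on $I_m$, where $f^1$ does not depend on $t$ and
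\begin{equation}\label{split}
\|f^1\|_{L^1}\ls\e_1T^{c_0/4},\qquad\|v^1\|_{X(H^{-2})}\ls\e_1\delta .
\end{equation}
Let $\kappa$ be small and $m'=\lfloor\kappa m\rfloor$. If $m'=0$, take $f^1=0$. Otherwise \eqref{B2} allows us to put $f-f(t_{m'})$ into $v^1$. By \eqref{data}, the part of $U_0$ in $|x|>T^\kappa$ also goes into $v^1$. The other part has $L^1$ norm $O(\e_0T^\kappa)$.

There remains $f(t_{m'})-U_0$. Its frequencies above $T^\kappa$ go into $v^1$, by \eqref{B1}. Call the rest $g$. We have $\|e^{is\Lambda}P_L\|_{L^{p'}\to L^{p'}}\ls\jp{s\lambda(L)}^2$. So Duhamel's formula and \eqref{Rdiff} give $\|g\|_{p'}\ls\e_1T^{C\kappa}$.

Split $g$ at the height $\e_1T^{-C'\kappa}$, with $C'$ large. Since $1<p'<2$, the lower part is $O(\e_1T^{-\kappa})$ in $L^2$, and the upper part is $O(\e_1T^{C''\kappa})$ in $L^1$. This proves \eqref{split} if $\kappa$ is small.

{\bf Step 2.} Define $\Theta_1,\Theta_2$ by $\Theta_1^N=\Theta_2^{\beta_1}=1/\delta$. Let $\mathcal S$ multiply the angular mode $\nu$ by $\varphi(|\nabla|/\Theta_1)\varphi(\nu/\Theta_2)$. This operator is bounded on $L^1$. Put
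\[
f^\flat=\mathcal Sf^1,\qquad v=f-f^\flat=\mathcal Sv^1+(1-\mathcal S)f,\qquad U^\flat=e^{-it\Lambda}f^\flat .
\]
Then $\|f^\flat\|_{W^{N,1}}\ls\e_1T^{c_0/2}$. By Lemma \ref{lin}, $U^\flat$ is admissible with size $C\e_1T^{-c_0/2}$.

By \eqref{B1} and \eqref{split}, $v$ is $O(\e_1\delta)$ in $X(H^{-2})$, and $O(\e_1)$ in $X(H^{N-2})$ and $X(H^{-2,\beta_1})$. H\"older's inequality gives
\[
\|v\|_{X(H^{s,b})}\ls\e_1\delta^{1-(s+2)/N-b/\beta_1},
\]
for $s\ge-2$ and $b\ge0$, as long as the exponent is nonnegative. Since $N\ge200/\beta_*$, the exponent is at least $\vartheta:=0.06\beta_*$ for $(s,b)=(12,\beta_0)$ and for $(s,b)=(N/2+6,1/5)$.

By \eqref{transfer} and Lemma \ref{time}, $U$ is therefore admissible with the stated control function and with size
\[
\fs=C\e_1m\delta^\vartheta\le C\e_1m^{-10}.
\]

{\bf Step 3.} Let $W=e^{-it\Lambda}v=U-U^\flat$. By symmetry of $Q$,
\[
f_t=e^{it\Lambda}\D\Big[\tfrac12Q(U,W)+\tfrac12Q(U^\flat,U)+\big(R(U)-R(U^\flat)\big)+R(U^\flat)\Big].
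\]
For the first two terms we use Lemma \ref{X}(iii) and Proposition \ref{tri}, summed over $K$-short intervals and over all frequencies. We bound the last two in $L^1_tH^{-2}$ by \eqref{Rdiff}, noting that $\|U^\flat\|_{H^{N-2}}\ls\e_1$. The result is
\[
\|f-f(t_m)\|_{X(H^{-2})}\ls m^6\fs\|v\|_X+m^6\e_1^2T^{-c_0/2}\ls\e_1^2m^7\delta^{1+\vartheta-2/N}.
\]
Since $(A-1)(\vartheta-2/N)\ge0.05\beta_*(A-1)\ge8$, this is $O(\e_1^2m^{-A})$. \qed

\section{Analysis of the phase functions}\label{s7}

We have
\[
\lambda'(r)=\frac{1+3r^2}{2(1+r^2)}\,\frac{\lambda(r)}r,\qquad\lambda''(r)=\frac{3r^4+6r^2-1}{4\lambda(r)^3}.
\]
So $\lambda'$ decreases up to a point $\gamma_0\approx0.393$ and increases afterwards, and $\lambda''(r)\approx r^{-1/2}$ for $r\ge1/2$. We use the notation of Step 1 in the proof of Lemma \ref{free}.

\begin{lemma}\label{geo}
In a near-resonant triple, the sign of the longest side is opposite to the other two signs. Moreover,
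\[
b>1/2,\qquad ac\gtrsim1,\qquad\lambda'(c)-\lambda'(a)\gtrsim\lambda'(c),\qquad\lambda'(c)-\lambda'(b)\gtrsim\lambda(a)/c .
\]
\end{lemma}

\begin{proof}
Any other choice of signs gives $|\Phi|\ge\lambda(a)$. Since $c-b\le a$, it follows that
\begin{equation}\label{mv}
\tfrac{15}{16}\lambda(a)\le\lambda(c)-\lambda(b)\le a\max(\lambda'(b),\lambda'(c)).
\end{equation}
The function $\lambda(r)/r$ decreases on $(0,1]$, and $\lambda'(r)\le0.7\lambda(r)/r$ for $r\le1/2$. If $b\le1/2$, then $c\le1$ and $\max(\lambda'(b),\lambda'(1))\le0.9\lambda(a)/a$, which contradicts \eqref{mv}.

So $b>1/2$, the maximum in \eqref{mv} is $\lambda'(c)\approx c^{1/2}$, and $ac\gtrsim1$. If $a\le1/2$, then \eqref{mv} gives $\lambda'(a)\le\frac34\lambda'(c)$. If $a\ge1/2$, then $\lambda(c)\ge\frac{31}{16}\lambda(a)$ forces $c\ge3a/2$, and we integrate $\lambda''$. The last bound follows from \eqref{mv}, since $\lambda''/\lambda'\approx1/c$ on $[b,c]$.
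\end{proof}

By Heron's formula, $\mathcal A^2\approx K^2aD$ for near-resonant triples. Therefore
\begin{equation}\label{Ksize}
\K^2\approx\big(K\lambda'(a)D\big)^{-1}.
\end{equation}

We use three standard facts about semialgebraic sets \cite{BCR}. They are stable under first-order definitions. In a semialgebraic family of subsets of $\R$, the number of components is bounded. Finally,
\begin{equation}\label{SA}
\text{a positive nonincreasing semialgebraic function of $R\ge2$ is at least $R^{-C}$.}
\end{equation}

\begin{lemma}\label{ker}
Fix $x$ and $\sigma$. The integral of $\K^2\,dy$ over the near-resonant triples with $r_1\approx L$, $\max r_j\approx K\le T$, $r_2\le r_3$, and $D\ge T^{-C}$ is $O(m\jp L^2K^{-1})$.
\end{lemma}

\begin{proof}
The fixed side $r_2$ is not the longest. The two varying sides are $c$ and some $e\in\{a,b\}$, and $\lambda(c)-\lambda(e)$ is constant. So $|\partial_yD|=1/\lambda'(e)-1/\lambda'(c)$, on each of a bounded number of intervals.

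If $e=a$, Lemma \ref{geo} gives $|\partial_yD|\gtrsim1/\lambda'(a)$. By \eqref{Ksize}, the integral is $\ls K^{-1}\int dD/D$. If $e=b$, then $L\approx K$ and $|\partial_yD|\gtrsim\lambda(a)K^{-2}$. Since $\lambda\lambda'\ge1/2$, the integral is $\ls K\int dD/D$.
\end{proof}

Let $\rho(\omega)$ be the real root of $\rho+\rho^3=\omega^2$. It is even and analytic on $\R$, and $(r_1,r_2,r_3)=(\rho(\omega_1),\rho(x),\rho(y))$. Let $\mathcal D_R$ be the set of near-resonant $(x,y,\sigma)$ with $\mathcal A>0$ and $1/R\le r_1\le R$. Put
\[
\Psi=(r_2+r_3)\min(\sin\theta,|\theta_{xy}|).
\]
The derivative $\theta_{xy}$ plays the role of the function $\Upsilon$ in \cite{DIPP}.

\begin{lemma}\label{nondeg}
There is $C_1$ such that, for $R\ge2$, the set $E_R=\mathcal D_R\cap\{\Psi<R^{-C_1}\}$ meets every line parallel to the $x$ or $y$ axis in a set of measure $O(1/R)$. At points of $\mathcal D_R$ where $\Psi\gtrsim R^{-C_1}$, the functions $K\theta$, $K^{1/2}\K$, $Kq_\iota$, and their derivatives of any fixed order, are $O(R^C)$.
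\end{lemma}

\begin{proof}
{\bf Step 1: no identical vanishing.} Fix $y\ne0$ and $\sigma$, and put $s=y-\sigma$ and $F=\rho^2$. We show that neither $\mathcal A^2$ nor $\theta_{xy}$ vanishes on an $x$-interval. Let
\[
P=\frac{F(x)+F(y)-F(x+y-\sigma)}{2\rho(x)\rho(y)},
\]
so that $P=\cos\theta$ when the triangle exists. For small $x\ne0$ we have $|r_1-r_3|\gtrsim|x|\gg r_2$, and hence $P^2>1$. In particular, the analytic function $\mathcal A^2=r_2^2r_3^2(1-P^2)/4$ is not identically zero.

Suppose $\theta_{xy}=0$ on an interval. Then $P_y^2=C^2(1-P^2)$ there, for a constant $C$. After multiplication by $\rho(x)^2$, this identity extends to all $x$ by analyticity. Small values of $x$ force $C=0$. So $P_y\equiv0$, which means
\[
\big(F(y)+F(x+s)-F(x)\big)\rho'(y)=F'(x+s)\rho(y)\qquad\text{for all }x .
\]
As $x\to+\infty$, we have $F'\to\infty$ and $F''\to0$. Hence $F'(x+s)(\rho(y)-s\rho'(y))\to F(y)\rho'(y)$. This is impossible, because $F(y)\rho'(y)\ne0$.

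{\bf Step 2: large frequencies.} Suppose $K\ge R^C$. Then $|x+y|\ls R^{3/2}$, and $\rho^{(l)}=O(K^{-1/2})$ at $x$ and $y$ for $l\ge1$. So $d=r_2-r_3$ and its derivatives are $O(R^CK^{-1/2})$. From $2\sqrt{r_2r_3}\sin(\theta/2)=(r_1^2-d^2)^{1/2}$ we obtain
\begin{equation}\label{asym}
\sqrt{r_2r_3}\,\theta=\rho(\omega_1)+O(R^CK^{-1/2}),\qquad\sqrt{r_2r_3}\,\theta_{xy}=\rho''(\omega_1)+O(R^CK^{-1/2}),
\end{equation}
and these expansions can be differentiated. With \eqref{qform} and the definition of $\K$, this gives the derivative bounds. If $K\le R^C$, those bounds follow from the chain rule, since all sides and $\sin\theta$ are then at least $R^{-C'}$.

{\bf Step 3: sublevel sets.} Consider all segments in $\mathcal D_R$ of length $1/R$ that are parallel to the $x$ axis. Let $\epsilon(R)$ be the infimum of $\min(1,\sup\Psi)$ over these segments. It is semialgebraic and nonincreasing.

We claim that $\epsilon(R)>0$. Otherwise, take a sequence of segments on which $\sup\Psi\to0$. If it has a bounded subsequence, we obtain a limit segment on which $r_j\gtrsim1/K$, and on which $\theta_{xy}=0$ wherever $\mathcal A>0$. This contradicts Step 1. If $K\to\infty$, then \eqref{asym} shows that $\rho''$ vanishes on an interval. But its only zeros are $\pm\lambda(\gamma_0)$.

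By \eqref{SA}, $\epsilon(R)\ge R^{-C_1}$. Each slice of $E_R$ in the $x$ direction is thus a union of $O(1)$ intervals of length at most $1/R$. The $y$ direction is symmetric.
\end{proof}

\section{Below the threshold}\label{s8}

\subsection{A chain of collinear resonances}
Squaring twice shows that
\[
\lambda(a+b)=\lambda(a)+\lambda(b)\iff(a+b)^2(9ab-4)=4(1-ab)^2 ;
\]
compare \cite[Lemma 10.1]{DIPP}. Since $(a+b)^2\ge4ab$, all solutions have $ab\in(4/9,1/2]$. By monotonicity in this range, each $a>0$ has exactly one partner $b(a)$, and $ab$ is a decreasing function of $a+b$. On such a triple, with signs $(+,+,-)$, we have $q_\iota=4c_*\sqrt{ab}/\jp{a+b}\ne0$.

Set $a_0=2$, $b_j=b(a_j)$, and $a_{j+1}=a_j+b_j$. Then $a_j\approx(1+j)^{1/2}$, $b_j\le1/4$, and $b_j-b_{j+1}\gtrsim a_j^{-3}$. In this section $n$ is a large integer, unrelated to $N$, and
\[
\mathcal M=\{a_0,\dots,a_n,b_0,\dots,b_{n-1}\}.
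\]
The points of $\mathcal M\cup\{a_{n+1},b_n\}$ are $\gtrsim n^{-3/2}$ apart. This set contains $b(\omega)$ and $\omega+b(\omega)$ for each $\omega\in\mathcal M$.

Let $\omega,\omega'\in\mathcal M$ and $\omega''=\iota\omega+\iota'\omega'\ne0$. By the separation and \eqref{SA},
\begin{equation}\label{div}
|\lambda(|\omega''|)-\iota\lambda(\omega)-\iota'\lambda(\omega')|\ge n^{-C},
\end{equation}
unless the interaction is one of the exact resonances of a triad $(a_j,b_j,a_{j+1})$ with $j<n$.

\subsection{Proof of Theorem \ref{inst}}
Fix an integer $k\ge9$ such that $k/2-1$ exceeds both $(k+1)\beta$ and $(2k+1)\alpha$. Exponents $C$ below may depend on $k$, but not on $N$. Let $\eta=n^{-C_2}$, where $C_2$ is larger than all of them by a large factor, and then take $N\gg kC_2$. Put
\[
\epsilon=\eta^{2k},\qquad\tau=\epsilon t\in[0,\pi/2],\qquad Y=(\eta^{2k+1}x_1,\eta^{k+1}x_2),\qquad\ell=\eta^{k/2-1}.
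\]
A packet with amplitude $\epsilon$ and an envelope in the variable $Y$ has $L^2$ norm about $\ell$.

{\bf Step 1: the envelopes.} We start from the ansatz
\[
V_1=\epsilon\sum_{\omega\in\mathcal M}\lambda(\omega)^{1/2}u_\omega(\tau,Y)e^{i(\omega x_1-\lambda(\omega)t)},
\]
and write $u_j=u_{a_j}$, $v_j=u_{b_j}$. The resonant terms, with $q_\iota$ frozen at the carrier frequencies, give
\begin{equation}\label{env}
i\partial_\tau u_j=\kappa_{j-1}v_{j-1}u_{j-1}+\kappa_j\overline{v_j}u_{j+1}+\mathcal D_{a_j}u_j,\qquad i\partial_\tau v_j=\kappa_j\overline{u_j}u_{j+1}+\mathcal D_{b_j}v_j .
\end{equation}
Here $v_{-1}=v_n=0$, and the $\kappa_j$ are real, with $|\kappa_j|\approx a_j^{1/4}$. The operator $\mathcal D_\omega$ has the symbol
\[
\epsilon^{-1}\big[\lambda(|(\omega+\eta^{2k+1}\Xi_1,\eta^{k+1}\Xi_2)|)-\lambda(\omega)\big].
\]
Its Taylor series in $\eta$ starts at order one, and the coefficients are differential operators of size $n^C$.

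Fix $\psi\in C_c^\infty(\R^2)$ with $0\le\psi\le1$ and $\psi=1$ on the unit disc. For $\varsigma\le1/n$ we prescribe, at $\tau=0$,
\[
u_0=\varsigma\psi,\qquad u_j=0\ \ (j\ge1),\qquad\kappa_jv_j=\sqrt{(j+1)(n-j)}\,\psi .
\]
We solve \eqref{env} as a formal series in $\eta$, up to order $2k$.

The leading term $(u^0,v^0)$ solves an ODE at each point $Y$, of the form $i\partial_\tau u^0=\mathsf H(v^0)u^0$ with $\mathsf H$ Hermitian. So $|u^0|=\varsigma\psi$, and each $\kappa_jv_j^0$ changes by $O(n^{1/4}\varsigma^2)$. Where $\psi=1$, the initial matrix $\mathsf H$ represents $z_1\partial_{z_2}+z_2\partial_{z_1}$ in the basis $\binom nj^{1/2}z_1^{n-j}z_2^j$. It generates the flow $z_1^n\mapsto(z_1\cos\tau-iz_2\sin\tau)^n$. By Duhamel's formula and unitarity,
\begin{equation}\label{flip}
|u^0_n(\pi/2,Y)|\ge\varsigma/2\qquad\text{for }|Y|\le1 .
\end{equation}

Since $\mathsf H$ is Hermitian and $\max_j|\kappa_j|\,|u^0|\le1$, the linearized ODE has a uniformly bounded propagator. Hence all coefficients of the series are supported in $\mathrm{supp}\,\psi$, and each of their derivatives is $O(n^C)$, uniformly in $\varsigma$. Also $\|u^0\|_{H^2_Y}\ls\varsigma n^C$. We fix $\varsigma=n^{-C}$ so small that
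\begin{equation}\label{weak}
\sum_j\lambda(a_j)^{1/2}\|\widehat{u_j^0}\|_{L^1}\le n^{-2}.
\end{equation}

{\bf Step 2: the approximate solution.} For each nonresonant interaction with $\omega''\ne0$, freeze the symbol and divide by the quantity in \eqref{div}. This gives a corrector $V_2$, which is a sum of packets of amplitude $O(n^C\epsilon^2)$. Let $V=V_1+V_2$. We claim that
\begin{equation}\label{res}
\big\|\Lambda^{-1/2}\big[V_t-\D(V+\tfrac12Q(V,V))\big]\big\|_2\ls n^C\epsilon^2\eta .
\end{equation}
Envelope frequencies $|\Xi|\ge1/\eta$ are negligible, by rapid decay. For the others, the moduli of the frequencies in a packet differ from that of a nonzero carrier by $O(n^C\epsilon\jp\Xi^2)$. So freezing the symbols, truncating the series, and the terms created by $V_2$ all contribute $O(n^C\epsilon^2\ell)$.

There remain the interactions with $\omega''=0$. Their inputs have opposite signs, and the output frequency $\xi$ is small. By \eqref{qform},
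\[
\lambda(|\xi|)^{1/2}|q_\iota|\ls n^C\epsilon|\xi|^{-1/4},
\]
up to polynomial factors in the envelope frequencies. We use $|\xi|\ge\eta^{k+1}|\Xi_2|$ and the local square integrability of $|\Xi_2|^{-1/4}$. These terms then contribute $n^C\epsilon^2\ell\eta^{-(k+1)/4}=n^C\epsilon^2\eta^{(k-5)/4}$. This proves \eqref{res}.

Let $U_0=V(0)\in C_c^\infty$. Its carrier frequencies are bounded, and its envelopes are multiples of $\psi$ and $\psi^2$. Therefore
\[
\|U_0\|_{H^N}+\|\jp\Omega^\beta U_0\|_2+\|\jp x^\alpha U_0\|_2\ls n^C\ell\,\big(\eta^{-(k+1)\beta}+\eta^{-(2k+1)\alpha}\big)\to0\quad\text{as }n\to\infty .
\]

{\bf Step 3: the error.} Let $\bar\e$ be small enough for Proposition \ref{loc} and Lemma \ref{Ham}. Suppose that $\|U(t)\|_{H^N}$ stays below $\bar\e$. Then $U$ exists up to $t_*=\pi/(2\epsilon)$. Let $\Pi$ be the sharp projection to $|\xi|\le n$. By the choice of $N$, both $(1-\Pi)U$ and $(1-\Pi)V$ are $O(\epsilon^3)$ in $H^4$.

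Put $Z=\Pi(U-V)$ and $y=\|\Lambda^{-1/2}Z\|_2$, and assume for now that $y\le\epsilon\eta^{1/2}$. Then $\|U\|_\B\ls n^C\epsilon\eta^{-(3k+2)/p}$ and $\|U\|_2\ls n^C\ell$. By \eqref{multi}, \eqref{Rdiff} and \eqref{res},
\[
(\partial_t+i\Lambda)Z=\D\Pi Q(V,Z)+\Lambda^{1/2}F,\qquad\|F\|_2\ls n^C\epsilon^2\eta .
\]
Consequently,
\[
\frac12\frac d{dt}y^2=\Q(V,Z,iZ)+O(n^C\epsilon^2\eta\,y).
\]
Write $V=V_b+V_r$, where $V_b$ consists of the leading terms $v_j^0$, cut off to $|\xi|\le1/2$. By \eqref{weak}, $\|\widehat{V_r}\|_{L^1}\ls\epsilon n^{-2}$. Since $|q_\iota|\ls1$, we get $|\Q(V_r,Z,iZ)|\ls\epsilon n^{-2}\lambda(n)y^2\ls\epsilon y^2$.

In $\Q(V_b,Z,iZ)$, the terms with $\iota_2=-\iota_3$ cancel by symmetry. The terms with $\iota_2=\iota_3$ are not near-resonant, by Lemma \ref{geo}, because $r_1\le1/2$. Hence $|q_\iota/\Phi|\ls1$ for these terms. We integrate by parts in time. We have
\[
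\|\widehat{V_b}\|_{L^1}\ls n^C\epsilon,\qquad\|\mathcal F[(\partial_t+i\Lambda)V_b]\|_{L^1}\ls n^C\epsilon^2 .
\]
By Young's inequality, the boundary terms are $O(n^C\epsilon y^2)$, and the new integrands are $O(n^C\epsilon^2y^2+n^C\epsilon^3\eta y)$.

Gronwall's inequality on $[0,t_*]$ now gives $y\ls n^C\epsilon\eta$. This improves the assumption on $y$, which therefore holds up to $t_*$.

By \eqref{flip}, the part of $U(t_*)$ with frequencies near $(a_n,0)$ has $L^2$ norm $\gtrsim\varsigma\ell$. So $\|U(t_*)\|_{H^N}\gtrsim n^{N/2}\varsigma\ell$, which tends to infinity with $n$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{endp}}
We test the second Picard iterate, as in \cite{Bo}. Fix a Schwartz function $U_0$. For small $\e$, Theorem \ref{main} applies to $\e U_0$. Insert these data in \eqref{quad}, divide by $\e^2$, and let $\e\to0$ with $t$ fixed. We find that
\[
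\mathcal I(t):=\int_0^te^{is\Lambda}\D Q(e^{-is\Lambda}U_0,e^{-is\Lambda}U_0)\,ds\quad\text{satisfies}\quad\sup_t\|\mathcal I(t)\|_2\ls\|U_0\|_{\mathcal Y}\|U_0\|_{H^N}.
\]

Let $\gamma_1=\sqrt2$, so that $\lambda(\gamma_1)=2\lambda(\gamma_1/2)$. For small $\delta$, take
\[
\widehat{U_0}(re^{i\theta})=\varphi((r-\gamma_1/2)/\delta)\,\varphi(\theta/w).
\]
In case (a) we set $w=1$ and omit the angular factor. In cases (b) and (c) we set $w=\delta^{1/2}$ and $w=\delta$. Then $\|U_0\|_{H^N}\approx(\delta w)^{1/2}$. Moreover $\|U_0\|_{\mathcal Y}\ls\delta^{1/2}$ in cases (a) and (b), and $\|U_0\|_{\mathcal Y}\ls\delta^{1-\alpha}$ in case (c), where we may assume $\alpha\ge0$.

Let $|\xi|=\gamma_1+s$, with $s>0$ small. The imaginary part of $\widehat{\mathcal I}(t,\xi)$ is an integral against $\sin(t\Phi)/\Phi$. As $t\to\infty$, it converges to an integral over the zero set of
\[
\Phi=\lambda(|\xi|)-\lambda(|\xi/2+\zeta|)-\lambda(|\xi/2-\zeta|),
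\]
with weight $1/|\nabla_\zeta\Phi|$. The other choices of signs are nonresonant.

At $\zeta=0$ we have $\Phi\approx s$, and the Hessian is negative definite because $\gamma_1/2>\gamma_0$. So the relevant zero set is a closed convex curve on which $|\zeta|\approx|\nabla_\zeta\Phi|\approx s^{1/2}$. On this curve, $q_\iota$ is close to a nonzero constant.

Let $c$ be small, $c^2\delta^2\le s\le c\min(\delta,w^2)$, and $|\arg\xi|\le cw$. On the arcs where $|\zeta\cdot\xi|\le c\delta$, both factors $\widehat{U_0}(\xi/2\pm\zeta)$ equal $1$. These arcs have length $\gtrsim\delta$, so the limit is $\gtrsim\delta s^{-1/2}$ in absolute value. By Fatou's lemma,
\[
\sup_t\|\mathcal I(t)\|_2\gtrsim\delta^{1/2}\Big(\log\frac{\min(\delta,w^2)}{c\delta^2}\Big)^{1/2}\|U_0\|_{H^N}.
\]
Letting $\delta\to0$ gives a contradiction in all three cases. \qed

\appendix
\section{The Dirichlet--Neumann operator}

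We prove Lemma \ref{Ham}. The analytic dependence of $G(h)$ on $h$ is classical \cite{CM,La}, but we need the specific bounds \eqref{multi}. For the surface tension term, these follow by expanding the square root.

On $\mathbb H=\R^2\times(-\infty,0)$, let $\widetilde h=e^{y|\nabla|}h$ and $u=\nabla_{x,y}e^{y|\nabla|}\phi$. Let $\mathcal W=W^{1,p}(\mathbb H)$, which is an algebra contained in $L^\infty$. Plancherel's theorem and a Littlewood--Paley decomposition give
\[
\|\nabla\widetilde h\|_{L^2(\mathbb H)}+\|u\|_{L^2(\mathbb H)}\ls\|U\|_2,\qquad\|\nabla\widetilde h\|_{\mathcal W}+\|u\|_{\mathcal W}\ls\|U\|_\B .
\]
The map $(x,y)\mapsto(x,y+\widetilde h)$ sends $\mathbb H$ onto the fluid domain. Thus $\int\phi\,G(h)\phi$ is the minimum of $\int_{\mathbb H}(1+E)\nabla\Psi\cdot\nabla\Psi$ over functions $\Psi$ with trace $\phi$, where
\[
E=\begin{pmatrix}\widetilde h_y\,\mathrm{Id}&-\nabla_x\widetilde h\\ -\nabla_x\widetilde h^{\,t}&(|\nabla_x\widetilde h|^2-\widetilde h_y)/(1+\widetilde h_y)\end{pmatrix}.
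\]

Let $\mathcal P$ be the orthogonal projection of $L^2(\mathbb H)^3$ onto the gradients of functions with zero trace. It is bounded on $L^p$, by reflection and Calder\'on--Zygmund theory. It is also bounded on $\mathcal W$. Indeed, it commutes with $\nabla_x$, and the remaining second derivative of the potential is given by the equation.

Since $\mathcal Pu=0$, the minimizer satisfies $\nabla\Psi=(1+\mathcal PE)^{-1}u$. Hence
\[
\int\phi\,G(h)\phi\,dx=\|u\|_2^2+\sum_{l\ge0}(-1)^l\jp{E(\mathcal PE)^lu,u}.
\]
Expand each $E$ in powers of $\nabla\widetilde h$. The part of degree $d$ is a sum of at most $C^d$ chains of multiplications and projections.

Mark any two of the $d$ inputs of a chain. Estimate the part to the right of both marked inputs in $\mathcal W$. Do the same for the part to their left, using $\mathcal P^*=\mathcal P$. Place the two marked inputs in $L^2$, and bound the operators between them on $L^2$. After symmetrization, this gives \eqref{multi}.

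The cubic term comes from $l=0$ and the linear part of $E$. An integration by parts, using that $u$ is the gradient of a harmonic function, gives the stated formula. \qed

\end{document}
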